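# Tightness of the maximum of branching Brownian motion and branching random walk in spatial environments, in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maximum of branching Brownian motion or branching random walk in a random spatial environment is known to be tight around its median in dimension one. Kriechbaum asked whether this holds in higher dimensions. We prove that it does. For every environment with branching rates bounded above and below, the maximum of any Lipschitz function over the particles has exponential tails around its median, uniformly in time and in the environment. Tightness persists in stationary environments whose rates may vanish, including mild Poissonian obstacles. For binary branching on $\mathbb Z^d$ we characterise the environments in which the maximal displacement is tight.

## 1. Introduction

### 1.1 The model

Let $d\ge1$. We treat two settings together.

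- $S=\mathbb R^d$, $|\cdot|$ is the Euclidean norm, and $X$ is standard Brownian motion.
- $S=\mathbb Z^d$, $|\cdot|$ is the $\ell^1$ norm, and $X$ is continuous-time simple random walk with total jump rate $1$. Integrals over $S$ are then sums.

Particles move independently as copies of $X$. A particle at $x$ is replaced by $k$ particles at rate $\beta_k(x)$, for $k\in\{0,2,3,\dots\}$. The measurable functions $\beta_k$ form the *environment*. Except in Theorem 4, we always assume
$$\beta_0(x)+\sum_{k\ge2}k^2\beta_k(x)\le b\quad\text{for all }x.\tag{B}$$
We sometimes also assume
$$\beta_0\equiv0,\qquad \sum_{k\ge2}\beta_k(x)\ge a>0\quad\text{for all }x.\tag{E}$$

Let $Z_t(A)$ be the number of particles in $A$ at time $t$, and let $(\mathcal F_t)$ be the natural filtration. Write $\mathbf P_x$ for the law of the process started from one particle at $x$, and $\mathbf P=\mathbf P_0$. The law of $X$ is $P_x$. Put
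$$B_R=\{x\in S:|x|\le R\},\qquad A^L=\{x\in S:\operatorname{dist}(x,A)\le L\},\qquad M_t^\phi=\max_{x\in\operatorname{supp}Z_t}\phi(x).$$
The choice $\phi(x)=|x|$ gives the maximal displacement, and $\phi(x)=x\cdot e$ gives the maximum in direction $e$.

### 1.2 Previous results

For constant rates, the maximum of branching Brownian motion was analysed by Bramson [2] for $d=1$, and by Mallein [17] and Kim, Lubetzky and Zeitouni [13] for $d\ge2$. Lubetzky, Thornett and Zeitouni [16] treated periodic rates for $d=1$.

For random environments on $\mathbb Z$, Černý and Drewitz [4] asked whether the centred maximum is tight. The following is known, always for $d=1$ and for rates bounded away from $0$ and $\infty$.

- Kriechbaum proved tightness along subsequences [14], and annealed tightness under a condition on the speed [15].
- Černý, Drewitz and Oswald [5] proved quenched tightness on $\mathbb R$ for stationary, mixing, locally Hölder environments, under the same type of speed condition.
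- Černý and Dalessi [3] proved quenched tightness for i.i.d. environments on $\mathbb Z$ and removed the speed condition. They note that their method does not directly give tail bounds.

The proofs in [3, 5, 15] use the independence of successive hitting-time increments, and [3, 5] also use the Sturmian principle on zero crossings. Both tools are one-dimensional. Kriechbaum [15, §1.1, question (ii)] asks whether an analogous result holds on $\mathbb Z^d$.

For $d\ge2$, shape theorems are known in random environments (Comets and Popov [6], in discrete time) and in periodic ones (Addario-Berry, Arellano Arias and Lin [1]). These have precision $o(t)$. Shabani [19] found the logarithmic correction for the periodic F-KPP equation with compactly supported data. To our knowledge, no tightness theorem was known for the maximum in a spatially random environment when $d\ge2$.

### 1.3 New results

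**Theorem 1.** *Assume (B) and (E). There are $C,c>0$, depending only on $d,a,b$, with the following properties.*

*(a) For all $t,L\ge0$ and all Borel sets $A\subseteq S$,*
$$\mathbf P(Z_t(A)>0)\;\mathbf P(Z_t(A^L)=0)\le Ce^{-cL}.$$

*(b) For all $t,L\ge0$, every $1$-Lipschitz $\phi:S\to\mathbb R$ and every median $m_t^\phi$ of $M_t^\phi$,*
$$\mathbf P(|M_t^\phi-m_t^\phi|>L)\le Ce^{-cL}.$$

*(c) For each $t\ge2$ there is a set $\Sigma_t$, determined by the environment, such that $\operatorname{supp}Z_t$ is within Hausdorff distance $C\log t$ of $\Sigma_t$ with probability at least $1-C/t$.*

The theorem applies to every realisation of a random environment satisfying (B) and (E). It therefore gives quenched and annealed tightness around the quenched median in all dimensions, which answers Kriechbaum's question. Already for $d=1$ it improves on [3, 5], since it needs no stationarity, mixing or regularity, and it gives exponential tails. We do not obtain a formula for the median.

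Next we drop (E). Let $G_R$ be the event that at every time there is a living particle whose ancestral path has never left $B_R$. Let $G=\bigcup_RG_R$.

**Theorem 2.** *Assume (B) and $\mathbf P(G)>0$. Let $m_t^\phi$ be a median of $M_t^\phi$ under $\mathbf P(\cdot\mid G)$. Then the family $\{M_t^\phi-m_t^\phi:\ t\ge0,\ \phi\ 1\text{-Lipschitz}\}$ is tight under $\mathbf P(\cdot\mid G)$.*

**Corollary 3.** *Consider a random environment whose law is invariant under translations by $\mathbb Z^d$. Suppose that almost surely (B) holds, $\beta_0\equiv0$, and $\sum_k\beta_k>0$ on a set of positive measure. Then $\mathbf P(G)=1$ for almost every environment, so Theorem 2 holds without conditioning.*

This covers bounded i.i.d. rates with an atom at zero, and periodic rates. It also covers the mild Poissonian obstacle model of Engländer [10] and Öz [18], even with no branching inside the obstacles.

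On the lattice, our hypotheses are also necessary.

**Theorem 4.** *Consider binary branching on $\mathbb Z^d$ at an arbitrary rate $\xi:\mathbb Z^d\to[0,\infty)$ for which the process does not explode. Let $\|\cdot\|$ be any norm and $M_t=M_t^{\|\cdot\|}$. The following are equivalent.*

*(i) There are numbers $m_t$ such that $(M_t-m_t)_{t\ge0}$ is tight.*

*(ii) There are $0<v_-<v_+<\infty$ such that $\mathbf P(v_-t\le M_t\le v_+t)\to1$ as $t\to\infty$.*

*(iii) $\xi$ is bounded and $\mathbf P(G)=1$.*

### 1.4 Method

We start from the bootstrap that Öz [18], building on [10], used for the total mass among mild obstacles. One first bounds the probability that a ball contains too few particles. Each of the many particles in the ball then makes an independent attempt at an unlikely event. In Section 5 this turns a small probability of occupying $A$ into a probability close to one, at the price of a delay $h$. Related uses of branching in tightness proofs go back to Dekking and Host [8].

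The difficulty is to remove the delay. Proposition 8 shows that a delay $h$ can be exchanged for an enlargement of $A$ by $O(h)$. As in [5], we prove this comparison first far ahead of the front, where the F-KPP equation is almost linear. Two ingredients replace the one-dimensional tools:

- an inequality obtained by inserting time into, or deleting time from, a Feynman–Kac path (Lemma 5);
- the maximum principle on a space-time cone around $A$.

## 2. Preliminaries

Unless stated otherwise, constants depend only on $d$ and $b$, and also on $a$ when (E) is assumed.

### 2.1 The free motion

Let $q_t(x,y)$, $Q_t$ and $\mathcal L$ be the transition density, semigroup and generator of $X$. Put $C_0=3^{d/2}$. We use four facts.

**(Q1)** If $3r/4\le r'\le r$, then $\int q_r(x,y)^2/q_{r'}(x,y)\,dy\le C_0e^{r}$.

**(Q2)** If $2r\le r'\le3r$, then $e^{|x-y|/2}q_r(x,y)\le C_0e^{2r}q_{r'}(x,y)$.

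**(Q3)** For each $K\ge1$ there is $\Gamma<\infty$ such that $P_x(|X_t-y|\le1)\ge e^{-\Gamma t}$ whenever $t\ge1$ and $|x-y|\le Kt$.

**(Q4)** For each $R$ there is $c_R>0$ such that $q_2(y,z)\ge c_Rq_1(0,z)$ for all $y\in B_R$ and $z\in S$.

*Brownian motion.* The integral in (Q1) equals $\big(r'^2/(r(2r'-r))\big)^{d/2}\le2^{d/2}$. For (Q2),
$$\frac{q_{r'}(x,y)}{q_r(x,y)}\ge3^{-d/2}e^{|x-y|^2/(4r)}\ge3^{-d/2}e^{|x-y|/2-r/4}.$$
(Q3) is immediate from the Gaussian density. (Q4) follows from $|y-z|^2\le2|y|^2+2|z|^2$.

*Random walk.* Write $q_r=\sum_n\pi_r(n)\Pi^n$, where $\pi_r$ is the Poisson$(r)$ law and $\Pi$ is the jump matrix. By Cauchy–Schwarz, the sum in (Q1) is at most
$$\sum_n\pi_r(n)^2/\pi_{r'}(n)=e^{(r-r')^2/r'}\le e^r.$$
For (Q2), note that $\pi_{r'}(n)\ge e^{-2r}2^n\pi_r(n)$ and that only $n\ge|x-y|$ contribute. For (Q3), following a fixed shortest path of length $n\le Kt$ has probability $e^{-t}(t/2d)^n/n!\ge e^{-t}(2dK)^{-Kt}$. For (Q4), use $q_2(y,z)\ge q_1(y,0)q_1(0,z)$.

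### 2.2 Moments and the F-KPP equation

Put $V=\sum_k(k-1)\beta_k$ and $\sigma=\sum_kk(k-1)\beta_k$. By (B), $|V|$, $\sigma$ and $\sum_k\beta_k$ are at most $b$. The semigroup
$$T_tf(x)=E_x\big[e^{\int_0^tV(X_s)ds}f(X_t)\big]$$
satisfies $e^{-bt}Q_tf\le T_tf\le e^{bt}Q_tf$ for $f\ge0$. The standard moment formulas (see [12]) are
$$\mathbf E_xZ_t(f)=T_tf(x),\qquad \mathbf E_xZ_t(f)^2=T_t(f^2)(x)+\int_0^tT_{t-r}\big[\sigma(T_rf)^2\big](x)\,dr,\tag{1}$$
where $Z_t(f)=\int f\,dZ_t$.

Let $w_A(t,x)=\mathbf P_x(Z_t(A)>0)$. It solves the F-KPP equation in mild form,
$$w(t)=Q_tw(0)+\int_0^tQ_s\big[g(\cdot,w(t-s,\cdot))\big]ds,\qquad g(x,w)=\sum_k\beta_k(x)\big[1-w-(1-w)^k\big].\tag{2}$$
By (B), $g(x,\cdot)$ is $b$-Lipschitz on $[0,1]$. We also have
$$e^{-br}Q_rw_A(t)\le w_A(t+r)\le e^{br}Q_rw_A(t).\tag{3}$$
For the lower bound, require that the initial particle neither branches nor dies before time $r$. The upper bound is a union bound over the particles at time $r$.

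Finally, integrating (Q2) gives $E_xe^{|X_t-x|/2}\le C_0e^{2t}$. Hence
$$w_A(t,x)\le T_t1_A(x)\le C_0e^{(b+2)t-\operatorname{dist}(x,A)/2}.\tag{4}$$

## 3. Estimates ahead of the front

In this section fix $x\in S$ and a Borel set $A$ of positive measure. Put $u(t)=T_t1_A(x)$, which is positive for $t>0$. Let $\widehat P_t$ be the probability measure with density
$$u(t)^{-1}e^{\int_0^tV(X_s)ds}1_A(X_t)$$
with respect to $P_x$. No constant below depends on $x$ or $A$.

**Lemma 5.** *For $r,r'>0$ and $0\le\alpha\le t-r$,*
$$\widehat E_t\left[\frac{q_{r'}(X_\alpha,X_{\alpha+r})}{q_r(X_\alpha,X_{\alpha+r})}\right]\le e^{b(r+r')}\,\frac{u(t-r+r')}{u(t)}.$$

*Proof.* Bound $\exp\int_\alpha^{\alpha+r}V(X_s)ds$ by $e^{br}$. By the Markov property, $u(t)$ times the left side is then at most $e^{br}T_\alpha Q_{r'}T_{t-\alpha-r}1_A(x)$. Now use $Q_{r'}\le e^{br'}T_{r'}$ and the semigroup property. ∎

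The right side does not depend on $\alpha$, because the environment does not depend on time. We can therefore estimate ratios of $u$ by averaging along the whole path, and then use them to control the last piece of the path.

Set $K_0=60b+40$.

**Lemma 6.** *(a) If $0<s\le t$ and $\operatorname{dist}(x,A)\ge K_0t$, then*
$$u(t)\le C_0e^{-(12b+8)s}u(t+s).$$

*For each $\Gamma>0$ there is $C_\Gamma<\infty$ such that the following hold.*

*(b) If $1\le s\le t/4$ and $u(t)\ge e^{-\Gamma t}$, then $u(t)\le e^{C_\Gamma s}u(t-s)$.*

*(c) If $1\le s\le t/2$, $u(t+2s)\ge e^{-\Gamma(t+2s)}$ and $L\ge C_\Gamma s$, then*
$$u(t+s)\le2e^{bs}\,T_t1_{A^L}(x).$$

*Proof.* (a) Let $n=\lceil t/s\rceil$, $r=t/n\in[s/2,s]$ and $r'=r+s\in[2r,3r]$. Put $\Delta_i=|X_{ir}-X_{(i-1)r}|$. Lemma 5 and (Q2) give, for $1\le i\le n$,
$$\widehat E_te^{\Delta_i/2}\le C_0e^{(3b+2)s}\,u(t+s)/u(t).$$
Under $\widehat P_t$ we have $\sum_i\Delta_i\ge K_0t=K_0nr$. By convexity,
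$$\frac1n\sum_ie^{\Delta_i/2}\ge e^{K_0r/2}\ge e^{K_0s/4}.$$
Average over $i$ and use $K_0/4-3b-2=12b+8$.

(b) Let $n=\lfloor t/(4s)\rfloor$, $r=t/n\in[4s,8s]$ and $r'=r-s\in[3r/4,r]$. Put $Y_i=(q_r/q_{r'})(X_{(i-1)r},X_{ir})$. By (Q1) and the Markov property, $E_x\prod_iY_i\le(C_0e^r)^n$. The density of $\widehat P_t$ is at most $e^{(b+\Gamma)t}$, so
$$\widehat E_t\prod_iY_i\le\big(C_0e^{(b+\Gamma+1)r}\big)^n.$$
Apply Lemma 5, the arithmetic–geometric mean inequality and Jensen's inequality, in that order:
$$e^{2br}\frac{u(t-s)}{u(t)}\ge\widehat E_t\Big[\frac1n\sum_iY_i^{-1}\Big]\ge\widehat E_t\Big[\Big(\prod_iY_i\Big)^{-1/n}\Big]\ge C_0^{-1}e^{-(b+\Gamma+1)r}.$$
Since $r\le8s$ and $s\ge1$, this proves (b).

(c) Apply Lemma 5 with horizon $t+s$ and $(\alpha,r,r')=(t,s,2s)$. Together with (Q2), and with (b) at time $t+2s$, this gives
$$\widehat E_{t+s}\,e^{|X_{t+s}-X_t|/2}\le C_0e^{(3b+2)s}\frac{u(t+2s)}{u(t+s)}\le e^{C'_\Gamma s}.$$
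Under $\widehat P_{t+s}$ we have $X_{t+s}\in A$. Markov's inequality therefore gives $\widehat P_{t+s}(X_t\notin A^L)\le e^{C'_\Gamma s-L/2}$. This is at most $1/2$ after enlarging $C_\Gamma$. Hence
$$\tfrac12u(t+s)\le E_x\big[e^{\int_0^{t+s}V(X_r)dr};X_t\in A^L\big]\le e^{bs}T_t1_{A^L}(x).\qquad∎$$

**Lemma 7.** *If $t>0$ and $\operatorname{dist}(x,A)\ge K_0t$, then $T_t1_A(x)\le(1+bC_0^2)\,w_A(t,x)$.*

*Proof.* By Cauchy–Schwarz and (Q1), $(Q_r1_A)^2\le C_0e^rQ_{3r/4}1_A$. Hence
$$(T_r1_A)^2\le C_0e^{(3b+1)r}T_{3r/4}1_A.$$
For $0<r\le t$, apply Lemma 6(a) with $(t-r/4,r/4)$ in place of $(t,s)$. This gives
$$T_{t-r}\big[\sigma(T_r1_A)^2\big](x)\le bC_0e^{(3b+1)r}u(t-r/4)\le bC_0^2e^{-r}u(t).$$
By (1), $\mathbf E_xZ_t(A)^2\le(1+bC_0^2)u(t)$. Finally, $w_A(t,x)\ge u(t)^2/\mathbf E_xZ_t(A)^2$ by Cauchy–Schwarz. ∎

## 4. Exchanging time for space

**Proposition 8.** *Assume (B). There is $C_1=C_1(d,b)$ such that for every Borel set $A$ and all $x\in S$, $t\ge0$ and $h\ge1$,*
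$$w_A(t+h,x)\le\max\big\{w_{A^{C_1h}}(t,x),\ e^{-(t+h)}\big\}.$$

*Proof.* We may assume that $A$ is nonempty and closed. Put
$$\delta(x)=\operatorname{dist}(x,A),\qquad K=2K_0,\qquad \ell=C_*h,\qquad F=A^{\ell+K+2}.$$
The constant $C_*\ge1$ will be taken large, and no other constant in Steps 1–3 depends on it. With $C_1=C_*+K+2$ we have $F\subseteq A^{C_1h}$.

**Step 1: outside the cone.** If $\delta(x)\ge\ell+Kt$, then (4) and $K/2\ge b+3$ give
$$w_A(t+h,x)\le C_0e^{(b+2)h-\ell/2-t}.\tag{5}$$
For large $C_*$ this is at most $e^{-(t+h)}$. It remains to prove
$$w_A(t+h,x)\le w_F(t,x)\tag{6}$$
when $\delta(x)<\ell+Kt$.

**Step 2: the boundary of the cone.** We first prove (6) for all $t\ge0$ and $x$ with
$$\ell+Kt\le\delta(x)\le\ell+Kt+1.\tag{7}$$

If $t\le1$, then $F$ contains the unit ball around $x$. If $t\ge1$, move a distance $\lfloor Kt\rfloor$ from $x$ along a shortest path to $A$. The resulting point $y$ has $\delta(y)\le\ell+2$, so $F$ contains the unit ball around $y$. By (3) and (Q3), in both cases
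$$w_F(t,x)\ge e^{-C_2(t+1)}$$
for some $C_2=C_2(d,b)$. Put $\eta=1/(4C_2)$.

*Case $t\le\eta\ell$.* Here $w_F(t,x)\ge e^{-C_2-\ell/4}$. Comparing with (5) gives (6) for large $C_*$.

*Case $t>\eta\ell$.* Fix $J\ge2$ with $2C_0(1+bC_0^2)e^{-4J}\le1$, and let $s=Jh$. For large $C_*$ we have $t\ge2s\ge4h$. Let $u(r)=T_r1_{A^1}(x)$.

The set $A^1$ contains a unit ball whose centre is at distance $\delta(x)\le(\eta^{-1}+K+1)t$ from $x$. By (Q3), $u(t+2s)\ge e^{-\Gamma(t+2s)}$ for some $\Gamma=\Gamma(d,b)$. Take $C_*\ge C_\Gamma J$. Since $(A^1)^\ell\subseteq F$, Lemma 6(c) gives
$$u(t+s)\le2e^{bs}T_t1_F(x).$$
Next, $\operatorname{dist}(x,A^1)\ge Kt\ge K_0(t+h)$ and $s/2\le s-h\le t+h$. So Lemma 6(a) gives
$$u(t+h)\le C_0e^{-(6b+4)s}u(t+s).$$
Finally, $\operatorname{dist}(x,F)\ge Kt-K-2\ge K_0t$, so Lemma 7 applies to $F$. Combining the three estimates,
$$w_A(t+h,x)\le u(t+h)\le2C_0(1+bC_0^2)e^{-4s}\,w_F(t,x)\le w_F(t,x).$$

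**Step 3: inside the cone.** Let $D(t,x)=w_F(t,x)-w_A(t+h,x)$. Both terms solve (2), so
$$D(t)=Q_tD(0)+\int_0^tQ_s\big[(\kappa D)(t-s)\big]ds$$
for a measurable function $\kappa(t,x)$ with $|\kappa|\le b$. By Gronwall's lemma, this linear equation has only one solution that is bounded on bounded time intervals. That solution is given by the Feynman–Kac formula. By the strong Markov property, for each stopping time $\tau\le t$,
$$D(t,x)=E_x\Big[e^{\int_0^\tau\kappa(t-s,X_s)ds}D(t-\tau,X_\tau)\Big].\tag{8}$$

Suppose $\delta(x)<\ell+Kt$. Let $\tau$ be the first $s\in[0,t]$ with $\delta(X_s)\ge\ell+K(t-s)$, and let $\tau=t$ if there is none.

In the first case $(t-\tau,X_\tau)$ satisfies (7), because $X$ is right-continuous with jumps of size at most one. So $D(t-\tau,X_\tau)\ge0$ by Step 2. In the second case $X_t\in F$, so $D(0,X_t)=1-w_A(h,X_t)\ge0$. Thus (8) gives $D(t,x)\ge0$, which is (6). ∎

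## 5. The bootstrap and the proof of Theorem 1

**Proposition 9.** *Assume (B). There are $C_3=C_3(d,b)$ and, for each $R\ge1$, a constant $c'_R>0$ with the following property. Let $t\ge0$ and $h,N\ge1$, and suppose that $p:=\mathbf P(Z_t(A)>0)>e^{-h}$. Then*
$$\mathbf P\big(Z_t(S)>0,\ Z_t(A^{C_3h})=0,\ Z_h(B_R)\ge N\big)\le e^{-c'_RpN}+e^{-h}.$$

*Proof.* Take $C_3\ge2C_1$ large, and let $F=A^{C_3h}$.

Suppose $t\ge h+2$. Since $p>e^{-t}$, Proposition 8 with delay $h+1$ gives $w_F(t-h-1,0)\ge p$. Let $f=w_F(t-h-2,\cdot)$. By (3) and (Q4), for $y\in B_R$,
$$w_F(t-h,y)\ge e^{-2b}Q_2f(y)\ge c_Re^{-2b}Q_1f(0)\ge c_Re^{-3b}p=:c'_Rp.$$
The particles in $B_R$ at time $h$ have independent descendants. Hence
$$\mathbf P(Z_t(F)=0\mid\mathcal F_h)\le\exp\big(-c'_R\,p\,Z_h(B_R)\big),$$
which gives the claim.

Suppose $t<h+2$, and let $\rho=C_3h/2$. By (4), $\mathbf P(Z_t(S\setminus B_\rho)>0)\le e^{-h}$ for large $C_3$. Since $p>e^{-h}$, the set $A$ must meet $B_\rho$, and so $F\supseteq B_\rho$. The event in the statement then forces a particle outside $B_\rho$, which has probability at most $e^{-h}$. ∎

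The next lemma is the lower-deviation bound for the mass in a ball. Its proof follows the two-stage scheme of [10] and [18, §5.2].

**Lemma 10.** *Assume (B) and (E). There are $\gamma\in(0,1)$ and $C$ such that, for all $h\ge1$,*
$$\mathbf P\big(Z_h(B_1)<e^{2\gamma h}\big)\le Ce^{-\gamma h}.$$

*Proof.* It suffices to treat large $h$. Let $K_1=2b+6$ and $s=\varepsilon h$, where $0<\varepsilon\le1/(2K_1)$.

The total population dominates a Yule process of rate $a$, whose size at time $s$ is geometric with parameter $e^{-as}$. Combine this with (4). Outside an event of probability at most $e^{-as/2}+C_0e^{-s}$, there are at least $e^{as/2}$ particles at time $s$, and all of them lie in $B_{K_1s}$.

From each of these particles follow the first child at every branching. This gives independent copies of $X$. We use the standard Gaussian lower bound
$$P_y(|X_r|\le1)\ge cr^{-d/2}e^{-C|y|^2/r}\qquad(r\ge1,\ |y|\le r);$$
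see [9] for the lattice. With $r=h-s\ge h/2$, each copy is in $B_1$ at time $h$ with probability at least $ch^{-d/2}e^{-2CK_1^2\varepsilon s}$. Fix $\varepsilon$ so small that $2CK_1^2\varepsilon\le a/8$.

On the good event, given $\mathcal F_s$, the variable $Z_h(B_1)$ dominates a sum of independent Bernoulli variables with mean
$$\mu\ge ch^{-d/2}e^{3as/8}\ge2e^{as/4}.$$
By Chebyshev's inequality, this sum is below $\mu/2$ with probability at most $4/\mu$. Take $\gamma=\varepsilon\min(a,1)/8$. ∎

**Proof of Theorem 1.** (a) We may assume $L=C_3h$ with $h\ge1$. If $p=\mathbf P(Z_t(A)>0)\le e^{-\gamma h}$, there is nothing to prove. Otherwise apply Lemma 10 and Proposition 9 with $R=1$ and $N=e^{2\gamma h}$. There are no deaths, so
$$\mathbf P(Z_t(A^L)=0)\le Ce^{-\gamma h}+\exp(-c'_1e^{\gamma h})+e^{-h}.$$

(b) Let $m=m_t^\phi$ and $L>0$. The set $A=\{\phi\ge m\}$ is occupied at time $t$ with probability at least $1/2$, and $A^L\subseteq\{\phi\ge m-L\}$. By (a),
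$$\mathbf P(M_t^\phi<m-L)\le2Ce^{-cL}.$$
For $A=\{\phi>m+L\}$, the set $A^{L/2}\subseteq\{\phi>m\}$ is unoccupied with probability at least $1/2$. By (a),
$$\mathbf P(M_t^\phi>m+L)\le2Ce^{-cL/2}.$$

(c) For $z\in\mathbb Z^d$ let $I_z=(z+[0,1)^d)\cap S$. Define
$$\Sigma_t=\{z\in\mathbb Z^d:\mathbf P(Z_t(I_z)>0)\ge t^{-d-1}\}.$$
By (4), there is $C'$ such that $\Sigma_t\subseteq B_{C't}$ and all particles lie in $B_{C't}$ with probability at least $1-1/t$. Only $O(t^d)$ cubes meet this ball. So with probability $1-O(1/t)$, every particle lies in a cube $I_z$ with $z\in\Sigma_t$.

Conversely, by (a), a given $z\in\Sigma_t$ has no particle within distance $L+d$ with probability at most $Ct^{d+1}e^{-cL}$. Take $L=(2d+2)c^{-1}\log t$ and sum over $z\in\Sigma_t$. ∎

**Remark (hitting times).** Kriechbaum [15] also proves tightness of hitting times. On $\mathbb Z^d$, under (B) and (E), this needs only Lemma 10. Let $H_A$ be the first time a particle visits $A$. For $y\in B_1$ we have $\mathbf P_y(H_A\le t+1)\ge c\,\mathbf P(H_A\le t)$. Conditioning on $\mathcal F_h$ as above gives
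$$\mathbf P(H_A\le t)\,\mathbf P(H_A>t+h+1)\le Ce^{-ch}.$$
So $H_A$ has exponential tails around its median, uniformly in nonempty $A$.

## 6. Environments without ellipticity

**Proof of Theorem 2.** A particle in $B_R$ leaves $B_R$ within one unit of time, without branching, with probability at least some $\varepsilon_R\in(0,1)$. Thus
$$\mathbf P(G_R^c\mid\mathcal F_n)\ge\varepsilon_R^{Z_n(B_R)}.$$
By Lévy's zero–one law, $Z_n(B_R)\to\infty$ along the integers, almost surely on $G_R$.

Let $0<\varepsilon<\mathbf P(G)/8$. Choose, in this order:

- $R\ge1$ with $\mathbf P(G\setminus G_R)\le\varepsilon$;
- $N\ge1$ with $e^{-c'_R\varepsilon N}\le\varepsilon$;
- an integer $h$ with $e^{-h}<\varepsilon$ and $\mathbf P(G_R,\ Z_h(B_R)<N)\le\varepsilon$.

Put $L=C_3h$. By Proposition 9, for all $t$ and $A$,
$$\mathbf P(Z_t(A)>0)\ge\varepsilon\quad\Longrightarrow\quad\mathbf P(G,\ Z_t(A^L)=0)\le4\varepsilon.\tag{9}$$

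Let $m=m_t^\phi$. For $A=\{\phi\ge m\}$ the hypothesis of (9) holds, so $\mathbf P(G,\ M_t^\phi<m-L)\le4\varepsilon$. For $A=\{\phi>m+2L\}$ the conclusion of (9) fails, because $\mathbf P(G,\ M_t^\phi\le m)\ge\mathbf P(G)/2>4\varepsilon$. Hence $\mathbf P(M_t^\phi>m+2L)<\varepsilon$. Since $L$ does not depend on $t$ or $\phi$, tightness follows. ∎

Let $\theta(x)=\mathbf P_x(G)$. The event $G$ does not depend on where the balls $B_R$ are centred. Also, for any $t$, it occurs if and only if it occurs for the descendants of one of the finitely many particles alive at time $t$.

Let $\lambda_R$ be the top eigenvalue of $\mathcal L+V$ on $B_R$ with Dirichlet boundary conditions. The next lemma is a standard criterion (compare [11]), and we include its proof.

**Lemma 11.** *Assume (B). If $\lambda_R>0$ for some $R$, then $\theta$ is bounded away from zero on bounded sets.*

*Proof.* Let $\lambda=\lambda_R$, and let $\varphi\ge0$ be the principal eigenfunction, normalised so that $\sup\varphi=1$. Let $W_t$ be the sum of $\varphi$ over the particles at time $t$ whose ancestral paths have stayed in $B_R$. Apply (1) to the process killed on leaving $B_R$, and use $\varphi^2\le\varphi$:
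$$\mathbf E_xW_t=e^{\lambda t}\varphi(x),\qquad\mathbf E_xW_t^2\le(1+b/\lambda)e^{2\lambda t}\varphi(x).$$
So $\mathbf P_x(W_t>0)\ge\varphi(x)/(1+b/\lambda)$ for all $t$, and hence $\theta\ge\varphi/(1+b/\lambda)$. Finally $\theta\ge e^{-b}Q_1\theta$, and $Q_1\theta$ is continuous and strictly positive. ∎

**Proof of Corollary 3.** Let $\mathbb P$ be the law of the environment. Here $V\ge0$. By the multiparameter ergodic theorem, the averages of $V$ over large centred cubes converge almost surely to $\mathbb E[\int_{I_0}V\mid\mathcal I]$, where $\mathcal I$ is the invariant $\sigma$-field. On the invariant event where this limit is zero, $V$ vanishes almost everywhere, almost surely. So the limit is almost surely positive.

The test function $f(x)=(1-|x|/R)_+$ has Dirichlet energy $O(R^{d-2})$, while $\int Vf^2\ge\frac14\int_{B_{R/2}}V$ is of order $R^d$. Hence $\lambda_R>0$ for large $R$. By Lemma 11, $\theta_*:=\inf_{I_0}\theta>0$ almost surely.

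Let $X$ be the line of descent that always follows the first child. It is a copy of the free motion, independent of the environment, and $\mathbf P(G\mid\mathcal F_n)\ge\theta(X_n)$. By Lévy's law, $\theta(X_n)\to0$ almost surely on $G^c$. Fatou's lemma and stationarity give, for each $\varepsilon>0$,
$$\mathbb E\,\mathbf P(G^c)\le\liminf_n\mathbb E\,\mathbf P(\theta(X_n)<\varepsilon)\le\mathbb P(\theta_*<\varepsilon).$$
Let $\varepsilon\downarrow0$. ∎

## 7. Proof of Theorem 4

Every norm is a multiple of a $1$-Lipschitz function, so Theorem 2 shows that (iii) implies (i).

**(i) implies (ii).** We may take $m_t\ge0$ to be a median of $M_t$. Let $p_0=e^{-1-\xi(0)}$ be the probability that nothing happens before time $1$. Choose $L$ such that
$$\mathbf P(|M_t-m_t|\ge L)<\min(p_0/2,\,1/6)\quad\text{for all }t.$$
For $t\le1$ we have $\mathbf P(M_t=0)\ge p_0$, so $m_t<L$. For all $t$ we have $\mathbf P(M_{t+1}\le m_t)\ge p_0/2$, so $m_{t+1}<m_t+L$. Thus $m_t\le L(t+1)$.

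For the lower bound, choose $s$ such that $P_0(\zeta(X_s)\ge L+1)\ge1/3$ for every linear functional $\zeta$ of dual norm one. This is possible because $\zeta(X_s)$ is symmetric and $P_0(|\zeta(X_s)|<L+1)\to0$ uniformly in $\zeta$. The latter holds since the coordinates of $X$ are independent and some coefficient of $\zeta$ is bounded away from zero.

At time $t$ take a maximal particle, at position $y$, and such a functional with $\zeta(y)=\|y\|$. Following one line of its descendants shows that $\mathbf P(M_{t+s}\ge m_t+L+1)\ge1/6$. Hence $m_{t+s}>m_t+1$, and so $m_t\ge\lfloor t/s\rfloor$. Together with tightness, the two bounds on $m_t$ give (ii).

**(ii) implies that $\xi$ is bounded.** Choose $K\ge1$ with $K\|e_1\|/2>v_+$, and let $\Gamma$ be as in (Q3). Suppose that $\xi(z)>\Gamma+3$ for some $z$.

With positive probability there is a particle at $z$ at time $1$. Its descendants that have never left $z$ form a linear birth–death process with growth rate $\xi(z)-1$. So with positive probability, $Z_{t/2}(\{z\})\ge e^{(\Gamma+1)t/2}$ for all large $t$.

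By (Q3), each particle at $z$ at time $t/2$ independently has probability at least $e^{-\Gamma t/2}$ of having a descendant within distance one of $z+\lfloor Kt/2\rfloor e_1$ at time $t$. Hence $\liminf_t\mathbf P(M_t>v_+t)>0$, which contradicts (ii).

**(ii) implies $\mathbf P(G)=1$.** We now know that $\xi$ is bounded. Conditioning on the first jump or branching gives
$$\mathcal L\theta+\xi\theta(1-\theta)=0.$$
Let $H=\mathcal L+\xi(1-2\theta)$, a bounded self-adjoint operator on $\ell^2(\mathbb Z^d)$. We claim that $H\le0$.

If $\theta\equiv0$, this follows from Lemma 11. Otherwise $\theta>0$ everywhere. Using
$$2f(x)f(y)\le f(x)^2\frac{\theta(y)}{\theta(x)}+f(y)^2\frac{\theta(x)}{\theta(y)},$$
we obtain, for finitely supported $f$,
$$\langle f,\mathcal Lf\rangle\le\sum f^2\,\frac{\mathcal L\theta}{\theta}=-\sum\xi(1-\theta)f^2.$$
So $\langle f,Hf\rangle\le-\sum\xi\theta f^2\le0$, which proves the claim.

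Fix $y$, and let $\psi(t,x)=\mathbf E_x[Z_t(\{y\});G^c]$. After a branching, $G^c$ must hold for both subtrees. Conditioning on the first event therefore gives
$$\partial_t\psi=\mathcal L\psi+\xi\big(2(1-\theta)\psi-\psi\big)=H\psi,\qquad\psi(0,\cdot)=(1-\theta(y))1_{\{y\}}.$$
Since $\psi$ is bounded on bounded time intervals, $\psi(t,0)=(1-\theta(y))\,e^{tH}(0,y)$.

We bound this kernel by Davies' method [7]. For $|\alpha|\le1$ and $1\le i\le d$, let $H_\alpha=e^{-\alpha x_i}He^{\alpha x_i}$. For real $f\in\ell^2$,
$$\langle f,H_\alpha f\rangle=\langle f,Hf\rangle+\frac{\cosh\alpha-1}{d}\,\langle f,f(\cdot+e_i)\rangle\le\alpha^2\|f\|_2^2.$$
Thus $e^{tH_\alpha}$ has operator norm at most $e^{\alpha^2t}$. Its $(0,y)$ entry is $e^{\alpha y_i}e^{tH}(0,y)$. Choosing $i$ and the sign of $\alpha$ suitably, we get
$$e^{tH}(0,y)\le e^{\alpha^2t-\alpha|y|_\infty}\qquad(0<\alpha\le1).$$

There is $v>0$ such that $\|y\|\ge v_-t$ implies $|y|_\infty\ge vt$. With $\alpha=\min(1,v/2)$,
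$$\mathbf P(M_t\ge v_-t,\ G^c)\le\sum_{|y|_\infty\ge vt}e^{-\alpha|y|_\infty/2}\longrightarrow0.$$
By (ii), $\mathbf P(G^c)=0$. ∎
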